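\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\theoremstyle{definition}
\newtheorem{rem}[theo]{{\it Remark}}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S^{d-1}}
\newcommand{\Hh}{\widehat H}
\newcommand{\K}{\mathcal K}
\newcommand{\C}{\mathcal C}
\newcommand{\Y}{\mathcal Y}
\newcommand{\F}{\mathcal F}
\newcommand{\Sig}{\overline{\Sigma_E}}
\newcommand{\Pc}{\Psi_h^{\mathrm{comp}}(M^\circ)}
\newcommand{\Oh}{O(h^\infty)}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{\emph{#1}} }

\title{Trace formulas and closed orbits through Coulomb collisions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Gutzwiller's trace formula, to all orders, for Schr\"odinger operators with attractive Coulomb singularities. The dimension $d\geq2$, the metric, the magnetic field and the number of nuclei are arbitrary. The sum runs over the periodic orbits of the regularized flow, and orbits that hit a nucleus contribute by the same rule as the others. We also prove the closed orbit formula of Du--Delos and Bogomolny, which expresses a photoabsorption spectrum as a sum over orbits that start and end at the nucleus. For hydrogen in a magnetic field, this yields the Garton--Tomkins oscillations, spaced by $3/2$ times the cyclotron frequency, with their exact amplitude. The main tool is a local, energy-independent form of the Fock map, which turns the Schr\"odinger equation at a collision into a smooth equation of real principal type.
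\end{abstract}
\maketitle

\section{Introduction}

In this article, we relate the spectrum of a Schr\"odinger operator with Coulomb singularities to its classical orbits, including the orbits that run into the singularities. Let $(M,\mathsf g)$ be a complete Riemannian manifold of dimension $d\geq2$, and let $M^\circ$ be $M$ with finitely many points, the \emph{nuclei}, removed. Let $\mathsf A$ be a smooth real one-form on $M$. Let $V\in C^\infty(M^\circ;\R)$ be bounded below outside any neighborhood of the nuclei, and suppose that in normal coordinates at each nucleus
\[
V(x)=-\frac{Z(x)}{|x|}+W(x),\qquad Z,W\in C^\infty,\qquad Z_0:=Z(0)>0.
\]
We study the Friedrichs extension from $C_c^\infty(M)$, in the sense of forms, of
\begin{equation}\label{eq:H}
\Hh=\tfrac12(hD-\mathsf A)^*(hD-\mathsf A)+V,\qquad U(t):=e^{-it\Hh/h}.
\end{equation}
Examples are the hydrogen atom in a magnetic field and one-electron molecules with fixed nuclei.

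The classical Hamiltonian is $H=\frac12|\xi-\mathsf A|^2_{\mathsf g}+V$. Its flow on $T^*M^\circ$ is incomplete, since orbits reach the nuclei in finite time. If these orbits are reflected, one obtains a smooth complete Hamiltonian flow $\Phi_t$ on a symplectic manifold $T^*M^\circ\cup\C$, where $\C$ is the set of collision states (see \S\ref{sub:flow}). We write $\Sig$ for the level set $\{H=E\}$ in this manifold and $\Sigma_E=\Sig\setminus\C$.

For the exact Coulomb operator, Lohr \cite{L25,L26} showed that the semiclassical measures are precisely the probability measures invariant under $\Phi_t$. His proof uses Fock's exact correspondence with spherical harmonics, which is lost under perturbation. Moreover, semiclassical measures do not record phases, and it is the phases that determine the spectrum. Two formulas are used in atomic physics to pass from orbits to spectra: the trace formula of Gutzwiller \cite{G71}, and the closed orbit formula of Du and Delos \cite{DD88} and Bogomolny \cite{B89}. Every energy surface of $H$ contains collision orbits, so the trace formula for smooth potentials does not apply to $\Hh$, even when the periodic orbits avoid the nuclei. The closed orbit formula involves nothing but collision orbits. We prove both.

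\subsection{Statement of Results}
Throughout, $f$ is a function with $\hat f\in C_c^\infty(\R)$, where $\hat f(t)=\int f(s)e^{-ist}ds$. Thus
\begin{equation}\label{eq:fh}
f_h:=f\Big(\frac{E-\Hh}{h}\Big)=\frac1{2\pi}\int\hat f(t)e^{itE/h}U(t)\,dt.
\end{equation}
The \emph{action} of an orbit segment is $\int\xi\cdot dx$, which converges at collisions. Let
\[
\mathcal P=\{(T,z)\in\R\times\Sig:\Phi_T(z)=z\}.
\]
We say that $\mathcal P$ is \emph{clean} if it is a submanifold whose tangent space at $(T,z)$ consists of all $(T',z')\in\R\times T_z\Sig$ with $d\Phi_Tz'+T'X_H=z'$. Each component $Y$ then has a constant action $S_Y$ and carries the canonical flow-invariant density $\mu_Y$ of \cite{DG75,Me92}. On $\{0\}\times\Sig$, this density is Liouville measure. On a nondegenerate orbit with primitive period $T^\sharp$ and linearized Poincar\'e map $P_\gamma$, its mass is $T^\sharp|\det(I-P_\gamma)|^{-1/2}$.

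\begin{theo}[Trace formula]\label{th:trace}
Suppose that $\{V\leq E+\varepsilon\}$ is relatively compact in $M$ for some $\varepsilon>0$, that $dH\neq0$ on $\Sigma_E$, and that $\mathcal P$ is clean for $T$ near $\operatorname{supp}\hat f$. Then the eigenvalues $E_j$ of $\Hh$ satisfy
\[
\sum_{|E_j-E|<\varepsilon/2}f\Big(\frac{E-E_j}{h}\Big)\sim\sum_{Y}e^{iS_Y/h}(2\pi h)^{\frac{1-\dim Y}{2}}\sum_{k\geq0}c_{Y,k}h^k,
\]
where $Y$ runs over the components of $\mathcal P$, and
\[
c_{Y,0}=\frac{e^{i\pi\sigma_Y/4}}{2\pi}\int_Y\hat f(T)\,d\mu_Y,\qquad\sigma_Y\in\mathbb Z.
\]
The Maslov factor $e^{i\pi\sigma_Y/4}$ is the usual one if $Y$ contains an orbit without collisions. Otherwise it is obtained by continuity from nearby orbit segments without collisions.
\end{theo}

In particular, the singularities produce no diffracted orbits and no logarithmic terms, at any order in $h$.

For the second formula, fix a nucleus $q$ and normal coordinates at $q$. Let $g\in L^2(\R^d)$ satisfy $|x|^Ng\in L^2$ for all $N$, and set
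\[
g_h=h^{-d}g(x/h^2)\,|dx|^{1/2},
\]
cut off to the coordinate ball. This state has the size of the Bohr radius $h^2$. If $g$ is a coordinate function times a low-lying bound state, then the spectral measure of $g_h$ is the dipole absorption spectrum. With $\F$ the unitary Fourier transform, define
\begin{equation}\label{eq:Y}
G(y)=|y|^{1-d}(\F g)\Big(\frac y{|y|^2}\Big),\qquad\Y(\omega)=\sqrt{2(2Z_0)^d}\,(\F G)(2Z_0\omega),\quad\omega\in\Sph.
\end{equation}
The function $G$ is locally $L^2$ and is a symbol at infinity. Hence $\F G$ is smooth away from $0$, and $\Y$ is smooth.

An orbit of energy $E$ that passes close to $q$ is labeled by a direction $\omega\in\Sph$ and an angular momentum $\ell\perp\omega$, see \eqref{eq:labels}. It collides if and only if $\ell=0$, and then it arrives and leaves along the ray $\R_+\omega$. Let $\mathcal Q$ be the set of $(T,\omega)$ such that the orbit of energy $E$ leaving $q$ along $\omega$ at time $0$ is again at $q$ at time $T$. Near such a point, the labels $(\omega',\ell')$ of the passage at time close to $T$ are smooth functions of $\omega$, and $\mathcal Q$ is identified with $\{\ell'=0\}$. We say that $\mathcal Q$ is \emph{clean} if this set is a submanifold with tangent space $\ker d\ell'$. On a component $Y$, the map $d\ell'$ is then an isomorphism from $(TY)^\perp$ to $(d\omega'(TY))^\perp$. We denote its determinant by $\det_\perp d\ell'$ and put
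\begin{equation}\label{eq:nu}
d\nu_Y=|{\det}_\perp d\ell'|^{-1/2}\,|d\omega|_Y^{1/2}\,|d\omega'|_Y^{1/2},
\end{equation}
where $|d\omega|_Y$ and $|d\omega'|_Y$ are the volume densities on $Y$ induced by the maps $\omega,\omega':Y\to\Sph$.

\begin{theo}[Closed orbit formula]\label{th:closed}
Let $E\in\R$, and suppose that $\mathcal Q$ is clean for $T$ near $\operatorname{supp}\hat f$. Then
\[
\langle f_hg_h,g_h\rangle\sim h^3\sum_Ye^{iS_Y/h}(2\pi h)^{\frac{d-1-\dim Y}2}\sum_{k\geq0}b_{Y,k}h^k,
\]
where $Y$ runs over the components of $\mathcal Q$, $S_Y$ is the action from nucleus to nucleus, and
\[
b_{Y,0}=e^{i\pi\sigma_Y/4}\int_Y\hat f(T)\,\Y(\omega)\overline{\Y(\omega')}\,d\nu_Y,\qquad\sigma_Y\in\mathbb Z.
\]
The leading term of the component $T=0$ is $h^3\hat f(0)\|\Y\|^2_{L^2(\Sph)}$.
\end{theo}

No compactness is assumed here, so $E$ may lie in the continuous spectrum. This lets us treat the best known example, in which the hypothesis can be checked by hand. Consider hydrogen in a uniform magnetic field of strength $B$, in atomic units:
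\[
\mathcal H_B=\tfrac12\big|D-\tfrac B2(-x_2,x_1,0)\big|^2-\frac1{|x|}\quad\text{on }L^2(\R^3).
\]

\begin{cor}[Garton--Tomkins oscillations]\label{cor:GT}
Let $g=x_1e^{-|x|}$. There are $C,\varepsilon>0$ and $\theta\in\frac\pi4\mathbb Z$ such that, for real $f$ with $\operatorname{supp}\hat f\subset\{|t|<\frac{4\pi}3+\varepsilon\}$, as $B\to0$,
\[
\frac{\langle f(\lambda-\mathcal H_B/B)g,g\rangle}{CB}=\hat f(0)+\frac34\sqrt{\frac{2\pi}{m_0}}\,B^{1/6}\operatorname{Re}\Big[\hat f\big(\tfrac{4\pi}3\big)e^{i(\frac{4\pi}3\lambda+S_0B^{-1/3}+\theta)}\Big]+O(B^{1/3}),
\]
locally uniformly in $\lambda\in\R$. Here
\[
S_0=\frac{4\,\Gamma(\frac16)\Gamma(\frac32)}{3\,\Gamma(\frac53)},\qquad m_0=\frac{2^{1/3}\,\Gamma(\frac16)^2}{6\,\Gamma(\frac23)^2}.
\]
\end{cor}

Thus the absorption near the field-free ionization threshold oscillates in the energy $\lambda B$ with period $\frac32B$, rather than with the Landau spacing $B$. This was observed in barium by Garton and Tomkins \cite{GT69}, and in hydrogen in \cite{H86}.

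Both theorems rest on a description of the propagator which remains valid at the instant of a collision. Its statement uses the variables $y,s$ of \S\ref{sub:flow}, the map $\K$ of \S\ref{sub:fock}, and a cutoff $c_0$ to the coordinate ball, equal to $1$ near the nucleus.

\begin{theo}\label{th:prop}
Let $z_0\in T^*M^\circ$ and $t_0\in\R$. For $t$ near $t_0$, and for $A\in\Pc$ microlocalized near $z_0$ with principal symbol $a$, the following hold modulo $\Oh_{L^2\to L^2}$.
\begin{enumerate}
\item If $\Phi_{t_0}(z_0)\notin\C$, the kernel of $U(t)A$ is a Lagrangian distribution associated with $\Lambda=\{(t,-H(z),\Phi_t(z),z)\}$, with symbol $(2\pi h)^{-d/2}a(z)|dt\,dz|^{1/2}$. Its phase and Maslov factor are the limits of those of nearby orbits without collisions.
\item If $\Phi_{t_0}(z_0)\in\C$, then $U(t)A=c_0\K\,\mathcal T(t)$. The kernel $\mathcal T(t,y,x')$ is a Lagrangian distribution associated with the continuation of $\Lambda$ across $y=0$, with symbol $(2\pi h)^{-d/2}a(z)|ds\,dz|^{1/2}$.
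\end{enumerate}
\end{theo}

The strategy is as follows. Inverting the momentum variable turns the Schr\"odinger equation near a nucleus into a smooth pseudodifferential equation (Lemma \ref{lem:conj}), and this gives Theorem \ref{th:prop}. A virial argument shows that no state of bounded energy can remain at a nucleus (Lemma \ref{lem:hide}). We can therefore use the propagator to move both the trace and the source $g_h$ away from the nuclei, where the usual calculus applies.

For smooth potentials, Theorem \ref{th:trace} is proved in \cite{BU91,Me92,CRR99,SZ02}, following \cite{DG75}. Paul and Uribe \cite{PU96} proved an analogue of Theorem \ref{th:closed} for coherent states and smooth potentials. Trace formulas are also known for cone points \cite{FW17} and for potentials singular along a hypersurface \cite{WYZ25}, where diffracted or reflected orbits appear.

The closest earlier work on Coulomb singularities is that of G\'erard and Knauf \cite{GK91}. They proved that semiclassical wavefront sets in $\R^3$ follow the regularized flow, using the Kustaanheimo--Stiefel map. Keraani \cite{K05} and Castella, Jecko and Knauf \cite{CJK08} used that map for semiclassical measures and resolvent bounds. These results locate a solution in phase space but do not give its phase. Weyl asymptotics with Coulomb singularities \cite{IS93} are obtained by rescaling and do not resolve nonzero periods. To our knowledge, neither formula has been proved before for an operator as in \eqref{eq:H}, outside exactly solvable cases.

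Several ingredients are classical. The compactification of momentum space is due to Fock \cite{F35} and Moser \cite{M70}; see \cite{Mi83} for the inversion used here. The smooth completion of phase space follows Knauf \cite{Kn02}. The idea of computing a trace on a piece of each orbit comes from Sj\"ostrand and Zworski \cite{SZ02}. We do not treat anisotropic singularities, triple collisions, or the ionic cores of non-hydrogenic atoms.

\subsection{Background: The regularized flow}\label{sub:flow}
Work in normal coordinates at a nucleus, and let $L_\alpha$ denote the components of $x\wedge\xi$. We first note that
\begin{equation}\label{eq:form}
H=\tfrac12|\xi|^2-\frac{Z(x)}{|x|}+\sum c_{\alpha\beta}(x)L_\alpha L_\beta+\sum a_j(x)\xi_j+W_1(x)
\end{equation}
with smooth coefficients. Indeed, $\gamma_{jk}=\mathsf g^{jk}-\delta^{jk}$ satisfies $\gamma_{jk}x_k=0$ by Gauss's lemma. The tensor
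\[
S_{jakb}=\partial_a\partial_b\gamma_{jk}+\partial_j\partial_k\gamma_{ab}-\partial_a\partial_k\gamma_{jb}-\partial_j\partial_b\gamma_{ak}
\]
is antisymmetric in $(j,a)$ and in $(k,b)$. Differentiating $\gamma_{jk}x_k=0$ gives $x_ax_bS_{jakb}=(x\cdot\partial)(x\cdot\partial+1)\gamma_{jk}$. Hence
\[
\gamma_{jk}(x)=x_ax_b\int_0^1t(1-t)S_{jakb}(tx)\,dt,
\]
which proves \eqref{eq:form}.

Now invert the momentum:
\begin{equation}\label{eq:kappa}
\xi=\frac y{|y|^2},\qquad x=x(y,\eta):=2(y\cdot\eta)y-|y|^2\eta.
\end{equation}
Direct computation gives
\begin{equation}\label{eq:ids}
|x|=|y|^2|\eta|,\qquad x\cdot\xi=y\cdot\eta,\qquad x\wedge\xi=y\wedge\eta,\qquad\xi\cdot dx=\eta\cdot dy+d(y\cdot\eta).
\end{equation}
So \eqref{eq:kappa} is symplectic, and the action is continuous across collision orbits. Let $\tau$ be dual to $t$. By \eqref{eq:form},
\begin{equation}\label{eq:p}
p:=|y|^2(\tau+H)=\frac12-\frac{Z(x)}{|\eta|}+\sum a_j(x)y_j+|y|^2\Big(\tau+W_1(x)+\sum c_{\alpha\beta}(x)L_\alpha L_\beta\Big)
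\end{equation}
is smooth near $y=0$, $\eta\neq0$. At bounded energy, $x\to0$ forces $y\to0$ and $|\eta|\to2Z_0$. Let $s$ be the parameter of the Hamiltonian flow of $p$ on $\{p=0\}$. Then
\begin{equation}\label{eq:transv}
\frac{dt}{ds}=|y|^2,\qquad\text{and}\qquad\frac{dy}{ds}=\frac{\omega}{4Z_0}\neq0\quad\text{at }y=0,\ \eta=2Z_0\omega.
\end{equation}
The bicharacteristics of $p$ are therefore the orbits of $H$, continued through the nucleus by reflection.

Locally, these bicharacteristics form a smooth symplectic manifold, and $t$ increases strictly along each of them. Evaluation at $t=0$ identifies this manifold with an open subset of $T^*M^\circ$, together with points at which $y=0$. The latter form $\C$. For each nucleus $q$ we get a Lagrangian submanifold $\C_q\cong\R_E\times\Sph_\omega$, to which the flow is nowhere tangent. Translation in $t$ is the flow $\Phi_t$. It is complete, because $M$ is complete, the speed is bounded away from the nuclei, and $\C\cap\Sig$ is compact.

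Each bicharacteristic near $\C_q$ crosses $\{y\cdot\eta=0\}$ transversally. At the crossing we set
\begin{equation}\label{eq:labels}
\omega=\eta/|\eta|,\qquad\ell=|\eta|\,y.
\end{equation}
There $-y\cdot d\eta=-\ell\cdot d\omega$. Hence the time elapsed since the crossing, the energy, and $(\omega,-\ell)\in T^*\Sph$ are canonical coordinates near $\C_q$. In them, $\C_q$ is the set where the elapsed time and $\ell$ vanish.

\subsection{Background: The Fock map at the north pole}\label{sub:fock}
Let $\F_h$ be the unitary semiclassical Fourier transform. Define $\K$ and $J$ by
\[
\F_h(\K\varphi)(\xi)=|\xi|^{-d-1}\varphi\Big(\frac\xi{|\xi|^2}\Big),\qquad\F_h(Jr)(\xi)=|\xi|^{1-d}r\Big(\frac\xi{|\xi|^2}\Big).
\]
Since $d\xi=|y|^{-2d}dy$, we have
\begin{equation}\label{eq:norms}
\|\K\varphi\|=\||y|\varphi\|,\quad\|\K\varphi\|_{H_h^1}=\|\langle y\rangle\varphi\|,\quad\|Jr\|_{H_h^{-1}}\leq\|r\|,\quad\langle Jr,\K\varphi\rangle=\langle r,\varphi\rangle.
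\end{equation}
Away from $y=0$, both maps are elliptic Fourier integral operators quantizing \eqref{eq:kappa}. They commute with rotations, and
\begin{equation}\label{eq:inter}
\K=J|y|^2,\qquad hD_{x_j}\K=Jy_j,\qquad-h^2\Delta\,\K=J,\qquad|x|^{-1}\K=J|hD_y|^{-1}.
\end{equation}
The first three identities are immediate. The last is the conformal covariance used by Fock. In momentum space, $|x|^{-1}$ is convolution with a multiple of $|\xi|^{1-d}$, and $|\xi-\xi'|=|y-y'|/(|y||y'|)$.

\subsection{Background: Lagrangian distributions}
We work with half-densities. We write $\Pc$ for the compactly microlocalized pseudodifferential operators with kernels compactly supported in $M^\circ\times M^\circ$; see \cite{Z12}. All amplitudes have expansions in integer powers of $h$, up to an overall power. A Lagrangian distribution has a phase $S$, which is a primitive of the canonical one-form on its Lagrangian, and a half-density symbol $\sigma$ with values in the Maslov bundle. We normalize $\sigma$ so that $\|u\|^2=\int|\sigma|^2$ to leading order. Besides transversal composition, we use two standard facts \cite{D74,DG75,Me92,GS13}.

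\begin{itemize}
\item[(L1)] Let $\mathbf P$ be a pseudodifferential operator with real principal symbol $p$. Let $\Lambda\subset\{p=0\}$ be a Lagrangian which is a flow box for the Hamiltonian field of $p$. A Lagrangian distribution on $\Lambda$ that solves $\mathbf P\varphi=\Oh$ near one end of the box extends to such a solution along the whole box, by solving transport equations.
\item[(L2)] Let $u_1,u_2$ be Lagrangian distributions on an $n$-manifold whose Lagrangians meet cleanly. A component $Y$ of the intersection contributes to $\langle u_1,u_2\rangle$ the expansion
\[
(2\pi h)^{(n-\dim Y)/2}e^{i(S_1-S_2)/h}\sum_{k\geq0}c_kh^k.
\]
Here $c_0$ is the integral over $Y$ of a density obtained from $\sigma_1\overline{\sigma_2}$ by symplectic linear algebra, times a locally constant Maslov factor, which is an eighth root of unity.
\end{itemize}

\section{Proofs of Theorems \ref{th:trace}, \ref{th:closed}}

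We use Theorem \ref{th:prop} and Lemmas \ref{lem:conj}, \ref{lem:hide}, all proved in \S\ref{sec:coll}. By Lemma \ref{lem:conj}, the operator in Theorem \ref{th:prop}(2) is $\Oh$ outside a small neighborhood of the nucleus. A partition of unity therefore gives the following statement.
\begin{equation}\label{eq:global}
\parbox{0.85\textwidth}{If $\chi\in C_c^\infty(M^\circ)$ and $A\in\Pc$, then on bounded time intervals the kernel of $\chi U(t)A$ is a Lagrangian distribution on $\Lambda$, modulo $\Oh_{L^2\to L^2}$.}
\end{equation}
Let $\Pi$ be the spectral projection of $\Hh$ onto $[E-h^{1/2},E+h^{1/2}]$. Since $f$ is Schwartz, $f_h=\Pi f_h\Pi+\Oh$.

For each nucleus $q$, Lemma \ref{lem:hide} provides a time $t_0>0$, a real cutoff $b_q$ equal to $1$ near $q$, and an operator $Q_q\in\Pc$ such that
\begin{equation}\label{eq:move}
b_qU(t_0)\Pi=b_qU(t_0)Q_q\Pi+\Oh.
\end{equation}
The operator $Q_q$ is microlocally the identity near $\Sig\cap\operatorname{supp}(b_q\circ\Phi_{t_0})$, and we take it microlocalized close to this set. The same $t_0$ may be used for all nuclei.

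\subsection{Proof of Theorem \ref{th:trace}}
\step{Step 1: Moving the trace away from the nuclei.}
Near the nuclei, $V\geq\frac14h^2\Delta-Ch^{-2}$ in the sense of forms. Together with the hypothesis on $\{V\leq E+\varepsilon\}$, this shows that the spectrum below $E+\varepsilon/2$ consists of $O(h^{-C})$ eigenvalues. We may thus restrict the sum to $|E_j-E|\leq h^{1/2}$.

Let $\psi$ be a normalized eigenfunction with such an eigenvalue, and let $b=\sum_qb_q$. By elliptic and Agmon estimates, $(1-b)\psi=A_0\psi+\Oh$, where $A_0\in\Pc$ has symbol $1-b$ near $\Sigma_E$. Since $U(t_0)\psi$ is a unimodular multiple of $\psi$, two applications of \eqref{eq:move} give
\[
\langle b_q\psi,\psi\rangle=\langle b_qU(t_0)\psi,U(t_0)\psi\rangle=\langle A_q\psi,\psi\rangle+\Oh,
\]
where
\[
A_q:=Q_q^*U(-t_0)b_qU(t_0)Q_q=Q_q^*Q_q-Q_q^*U(-t_0)(1-b_q)U(t_0)Q_q.
\]
The factor $1-b_q$ vanishes near $q$, and $U(t_0)Q_q$ is $\Oh$ near the other nuclei. By \eqref{eq:global} and transversal composition, $A_q\in\Pc$ modulo $\Oh$. Its symbol on $\Sigma_E$ is $b_q\circ\Phi_{t_0}$.

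Put $A=A_0+\sum_qA_q$. Then $\langle A\psi,\psi\rangle=1+\Oh$, uniformly in $\psi$. As the trace norm of $A$ is $O(h^{-d})$, we obtain
\begin{equation}\label{eq:reduce}
\sum_{|E_j-E|<\varepsilon/2}f\Big(\frac{E-E_j}h\Big)=\operatorname{tr}(f_hA)+\Oh,\qquad a|_{\Sigma_E}=1-b+b\circ\Phi_{t_0},
\end{equation}
where $a$ is the principal symbol of $A$.

\step{Step 2: Stationary phase.}
Choose $\chi\in C_c^\infty(M^\circ)$ with $A\chi=A$. By \eqref{eq:fh}, $\operatorname{tr}(f_hA)$ is the pairing on $\R\times M^\circ\times M^\circ$ of the kernel of $(2\pi)^{-1}\hat f(t)\chi U(t)A$ with $e^{-itE/h}\delta(x-x')$. The first is Lagrangian by \eqref{eq:global}. The second is Lagrangian on $\{(t,-E,z,z)\}$, with symbol $(2\pi h)^{-d/2}|dt\,dz|^{1/2}$.

The two Lagrangians meet cleanly along the part of $\mathcal P$ where $z\notin\C$. Their symbols are the same as for a smooth potential. So (L2) gives an expansion of the stated form, in which the leading coefficient of $Y$ is
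\begin{equation}\label{eq:lead}
\frac1{2\pi}\int_Ye^{i\pi\sigma(T,z)/4}\hat f(T)\,a(z)\,d\mu_Y.
\end{equation}
The phase is the action. The action and the Maslov factor are locally constant on the part of $Y$ where $z\notin\C$.

\step{Step 3: Removing the cutoff.}
The action is clearly unchanged when $z$ is moved along its orbit. The same holds for the Maslov factor. To see this, let $z$ and $\Phi_t(z)$ both lie outside $\C$, and let $A'\in\Pc$ be microlocalized near $\Phi_t(z)$. By Theorem \ref{th:prop}(1), $U(-t)A'U(t)$ is pseudodifferential with symbol $a'\circ\Phi_t$. Moreover,
\[
\operatorname{tr}(f_hA')=\operatorname{tr}\big(f_hU(-t)A'U(t)\big).
\]
Apply Step 2 to both sides, with $\hat f$ supported near $T$. Since $\mu_Y$ is invariant, the Maslov factors at $z$ and $\Phi_t(z)$ agree.

Every point of $Y$ can be moved off $\C$ by the flow. Hence the action and the Maslov factor extend to locally constant functions on $Y$, and so are constant. Finally, \eqref{eq:reduce} and the invariance of $\mu_Y$ give $\int_Y\hat fa\,d\mu_Y=\int_Y\hat f\,d\mu_Y$. With \eqref{eq:lead}, this proves the theorem.\qed

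\subsection{Proof of Theorem \ref{th:closed}}
\step{Step 1: Moving the source.}
Write $b=b_q$ and $Q=Q_q$. We have $g_h=bg_h+\Oh$. The adjoint of \eqref{eq:move} then gives $\Pi U(-t_0)g_h=\Pi g'+\Oh$, where $g':=(U(t_0)Q)^*g_h$. Since $f_h$ commutes with $U(t_0)$,
\begin{equation}\label{eq:gprime}
\langle f_hg_h,g_h\rangle=\langle f_hg',g'\rangle+\Oh.
\end{equation}

\step{Step 2: The moved source is Lagrangian.}
We claim that $g'$ is a Lagrangian distribution on $\Phi_{-t_0}(\C_q)$. We also claim that near energy $E$, in the coordinates $(E',\omega)$ of $\C_q$, its symbol is
\begin{equation}\label{eq:symb}
h\,\Y(\omega)\,|dE'\,d\omega|^{1/2},
\end{equation}
up to a Maslov factor.

Split $Q$ into pieces with small microsupport. A piece that is away from $\C_q$ at time $t_0$ contributes $\Oh$ to $g'$, because $g_h$ is $\Oh$ away from $q$. For any other piece, Theorem \ref{th:prop}(2) and \eqref{eq:norms} show that its contribution is $\mathcal T(t_0)^*r_h+\Oh$, where $Jr_h=h^{-d}g(x/h^2)$. Scaling gives
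\[
r_h(y)=h^{1-d/2}G(y/h),\qquad\F_hr_h=h\,\F G.
\]
On the microsupport of $\mathcal T$, the variable $\eta$ is bounded and bounded away from $0$. There $r_h$ is a Lagrangian distribution on the fiber $\{y=0\}$, with symbol $h\,\F G(\eta)|d\eta|^{1/2}$.

Now $\mathcal T(t_0)^*r_h$ is the adjoint of $\mathcal T$, regarded as an operator into functions of $(t,y)$, applied to $\delta(t-t_0)r_h(y)$. The canonical relation of $\mathcal T$ sends an initial point to its bicharacteristic in $\{p=0\}$. The Lagrangian $\{t=t_0,\ y=0\}$ meets $\{p=0\}$ transversally, since $\partial_\eta p\neq0$ there. The composition is therefore transversal, and its Lagrangian is $\Phi_{-t_0}(\C_q)$.

The symbol of $\mathcal T$ contains the factor $|ds|^{1/2}$, and $s$ is conjugate to $p$. So the symbol of the composition is obtained by dividing $h\,\F G(\eta)|d\tau\,d\eta|^{1/2}$ by $|dp|^{1/2}$ and restricting to $p=0$. No power of $2\pi h$ arises, as one checks in the model case $p=\tau$, $\mathcal T(t)=I$. At $y=0$ we have $p=\frac12-Z_0/|\eta|$, and so
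\[
\frac{|d\tau\,d\eta|}{|dp|}\Big|_{p=0}=\frac{(2Z_0)^{d+1}}{Z_0}\,|dE'\,d\omega|=2(2Z_0)^d\,|dE'\,d\omega|.
\]
By \eqref{eq:Y}, this is \eqref{eq:symb}. The phase of $g'$ is the action measured from the collision, by \eqref{eq:ids}.

\step{Step 3: Stationary phase.}
By \eqref{eq:fh}, the right side of \eqref{eq:gprime} is the pairing on $\R\times M^\circ$ of $(2\pi)^{-1}\hat f(t)U(t)g'$ with $e^{-itE/h}g'$. Both are Lagrangian over the support of $g'$, by \eqref{eq:global}. After applying the symplectic map $\Phi_{t_0}$, their Lagrangians are
\[
\{(t,-H(z),\Phi_t(z)):z\in\C_q\}\qquad\text{and}\qquad\{(t,-E,z):z\in\C_q\}.
\]
Both symbols are \eqref{eq:symb} times $|dt|^{1/2}$. The intersection is $\mathcal Q$, and the difference of the phases on it is the action of the closed orbit.

We compute the density in (L2) in the canonical coordinates following \eqref{eq:labels}. The equations $H=E$ and $t=T(\omega)$ eliminate the time and energy variables, with Jacobian $1$. What remains is the intersection in $T^*\Sph$ of two Lagrangians. One is the image $\omega\mapsto(\omega',\ell')$ of the zero section, with half-density $|d\omega|^{1/2}$. The other is the zero section, with half-density $|d\omega'|^{1/2}$. They meet cleanly by hypothesis. The directions normal to $Y$ give the factor $|\det_\perp d\ell'|^{-1/2}$, and the tangent directions give $|d\omega|_Y^{1/2}|d\omega'|_Y^{1/2}$. This is \eqref{eq:nu}. The prefactor is
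\[
(2\pi)^{-1}h^2(2\pi h)^{(d+1-\dim Y)/2}=h^3(2\pi h)^{(d-1-\dim Y)/2}.
\]
At $T=0$ the return map is the identity, so the Maslov factor is $1$ and $\nu_Y$ is the surface measure.\qed

\subsection{Proof of Corollary \ref{cor:GT}}
Put $h=B^{1/3}$. The dilation $x\mapsto h^2x$ takes $g$ to $g_h$ and $\mathcal H_B/B$ to $\Hh/h$, where $\mathsf A=\frac12(-x_2,x_1,0)$ and $V=-1/|x|$. We apply Theorem \ref{th:closed} with $E=0$ and the function $f(\lambda+\cdot)$, whose Fourier transform is $e^{i\lambda t}\hat f$.

\step{Step 1: The shortest closed orbits.}
Collision orbits have zero angular momentum about the $x_3$-axis. In a frame rotating with angular speed $\frac12$, they are governed by $\frac12|\xi|^2-1/r+\rho^2/8$, where $r=|x|$ and $\rho^2=x_1^2+x_2^2$. At zero energy,
\[
\frac{d^2}{dt^2}\frac{r^2}2=\frac1r-\frac{\rho^2}2,\qquad\dot r^2\leq\frac2r-\frac{\rho^2}4.
\]
Hence $w=r^{3/2}$ satisfies
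\[
\ddot w=\frac32r^{-1/2}\Big(\frac{d^2}{dt^2}\frac{r^2}2-\frac{\dot r^2}2\Big)\geq-\frac9{16}\rho^2r^{-1/2}\geq-\frac9{16}w.
\]
Suppose the first return to the nucleus is at time $T$. Integrating against $\sin(\pi t/T)$ gives $T\geq4\pi/3$, with equality only if $\rho\equiv r$. Equality does hold for the equatorial orbits
\[
\rho(t)=2\sin^{2/3}(3t/4),\qquad0\leq t\leq4\pi/3.
\]
They form a circle $Y$, and their action is $\int\dot\rho^2dt=S_0$. In the original frame, $\omega'$ is $\omega$ rotated by $2\pi/3$ about the axis.

\step{Step 2: Cleanness.}
The axial component of $\ell'$ vanishes identically. The derivative $\zeta$ of $x_3$ with respect to the initial latitude solves $\ddot\zeta=-\zeta/\rho^3$, with $\zeta/\rho\to1$ as $t\to0$. Substitution gives
\[
\zeta/\rho={}_2F_1\big(\tfrac23,\tfrac23;\tfrac76;\sin^2(3t/8)\big).
\]
Up to sign, the derivative of the remaining component of $\ell'$ is the limit of $\rho\dot\zeta-\zeta\dot\rho=\rho^2\frac d{dt}(\zeta/\rho)$ as $t\to4\pi/3$. As $u\to1$,
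\[
{}_2F_1\big(\tfrac23,\tfrac23;\tfrac76;u\big)\sim\Gamma(\tfrac76)\Gamma(\tfrac16)\Gamma(\tfrac23)^{-2}(1-u)^{-1/6},
\]
and this relation may be differentiated. The limit is therefore $m_0\neq0$. So $Y$ is clean, and $d\nu_Y=m_0^{-1/2}d\phi$, where $\phi$ is the azimuth. In particular $Y$ is isolated in $\mathcal Q$. By compactness, there are no other closed orbits with $0<T<4\pi/3+\varepsilon$ if $\varepsilon$ is small.

\step{Step 3: The amplitude.}
Up to nonzero constants, $\F g=\xi_1(1+|\xi|^2)^{-3}$, so that
\[
G(y)=y_1\big[(1+|y|^2)^{-2}-(1+|y|^2)^{-3}\big],\qquad\F G(\eta)=\partial_{\eta_1}\big[(3-|\eta|)e^{-|\eta|}\big].
\]
At $|\eta|=2$ this gives $\Y=\kappa\,\omega_1$ with $\kappa\neq0$. Thus
\[
C:=\|\Y\|^2=\frac{4\pi}3|\kappa|^2,\qquad\int_Y\Y(\omega)\overline{\Y(\omega')}\,d\phi=\pi|\kappa|^2\cos\frac{2\pi}3=-\frac38C.
\]
For real $f$, the terms with $T=\pm4\pi/3$ are complex conjugates. Adding them to the term $T=0$ proves the corollary. The error is locally uniform in $\lambda$, since it depends on finitely many derivatives of $e^{i\lambda t}\hat f$.\qed

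\section{Propagating through a collision}\label{sec:coll}

In this section we prove Theorem \ref{th:prop} and the two lemmas used above. Fix a nucleus and a small neighborhood $\mathcal N$ of $\{y=0,\ |\eta|=2Z_0\}$, with $c_0=1$ near $x(\overline{\mathcal N})$.

\begin{lem}\label{lem:conj}
There is a pseudodifferential operator $P$, with principal symbol $|y|^2H$ on $\mathcal N$, with the following property. If $\varphi$ is polynomially bounded in $h^{-1}$ and compactly microlocalized in $\mathcal N$, then
\begin{equation}\label{eq:conj}
\Hh c_0\K\varphi=c_0JP\varphi+\Oh_{H^{-1}_h}.
\end{equation}
Moreover, $(1-c)\K\varphi=\Oh_{H^1_h}$ whenever $c\in C_c^\infty(\R^d)$ equals $1$ near $x(\operatorname{WF}_h\varphi)$.
\end{lem}

\begin{proof}
By \eqref{eq:norms}, errors that are $\Oh$ in the Schwartz class may be discarded.

\step{Step 1: Smooth multipliers.}
Let $c\in C_c^\infty(\R^d)$, and write $c(x)=\int\tilde c(k)e^{ik\cdot x}dk$ with $\tilde c$ Schwartz. Multiplication by $e^{ik\cdot x}$ has norm $O(\langle k\rangle)$ on $H_h^{\pm1}$. So the region $|k|>h^{-1/2}$ contributes $\Oh$, and we cut it off. In momentum space, $e^{ik\cdot x}$ is translation by $hk$. Hence, with $N=1-2hk\cdot y+h^2|k|^2|y|^2$,
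\begin{equation}\label{eq:special}
e^{ik\cdot x}Jr=J\Big[N^{\frac{1-d}2}\,r\Big(\frac{y-hk|y|^2}N\Big)\Big].
\end{equation}
The same formula holds for $\K$, with the exponent $-\frac{d+1}2$.

For $|k|\leq h^{-1/2}$ and bounded $y$, this change of variables is smooth and close to the identity. Take $r=e^{iy\cdot\eta/h}$ with $\eta$ bounded. Taylor expansion in $hk$ shows that the bracket in \eqref{eq:special} has the form
\[
e^{iy\cdot\eta/h}e^{ik\cdot x(y,\eta)}\Big(1+\sum_{1\leq j<n}h^jR_j(k,y,\eta)+O(h^n\langle k\rangle^{2n})\Big).
\]
Here the $R_j$ are polynomials vanishing at $k=0$, and the expansion may be differentiated in $(y,\eta)$. We now integrate against $\tilde c(k)$. On compactly microlocalized functions, this gives
\begin{equation}\label{eq:mult}
cJ=Jc^\flat+\Oh_{H_h^{-1}},\qquad c\K=\K c^\sharp+\Oh_{H_h^1},
\end{equation}
where $c^\flat$ and $c^\sharp$ are pseudodifferential operators with principal symbol $c(x(y,\eta))$. All lower order terms contain derivatives of $c$. The last assertion of the lemma follows.

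\step{Step 2: The Hamiltonian.}
By \eqref{eq:form}, in the coordinate ball
\[
\Hh=-\frac{h^2}2\Delta-Z(x)|x|^{-1}+\sum c_{\alpha\beta}(x)\widehat L_\alpha\widehat L_\beta+\sum\tilde a_j(x)hD_{x_j}+\widetilde W(x).
\]
Here $\widehat L_\alpha$ are the angular momentum operators. The coefficients $\tilde a_j,\widetilde W$ are smooth, polynomial in $h$, and equal to $a_j,W_1$ at $h=0$. We extend all coefficients from $\operatorname{supp}c_0$ with compact support. By Step 1, $[\Hh,c_0]\K\varphi=\Oh$.

We may also assume that $\F_h\varphi$ is supported away from $\eta=0$, because $|x|^{-1}:H_h^1\to H_h^{-1}$ has norm $O(h^{-1})$. Then \eqref{eq:inter} and \eqref{eq:mult} give \eqref{eq:conj}, with
\[
P=\frac12-Z^\flat|hD_y|^{-1}+\sum c_{\alpha\beta}^\flat|y|^2\widehat L_\alpha\widehat L_\beta+\sum\tilde a_j^\flat y_j+\widetilde W^\flat|y|^2.
\]
This is pseudodifferential on $\mathcal N$, and its principal symbol is $|y|^2H$ by \eqref{eq:p}.
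\end{proof}

\begin{proof}[Proof of Theorem \ref{th:prop}]
We take $t_0>0$; negative times are handled in the same way.

\step{Step 1: Approximate solutions suffice.}
Suppose that $u$ is smooth in $t$ with values in $H^1$ and has fixed compact support in $M$. Suppose that $e=(hD_t+\Hh)u$ is $\Oh$ in $C^1_tH_h^{-1}$. By duality with the local form bound, $(\Hh+i)^{-1}$ maps such functions into $L^2$ with at most a polynomial loss in $h$. So $e_1=(\Hh+i)^{-1}e$ is $\Oh$ in $C^1_tL^2$, and
\[
(hD_t+\Hh)(u-e_1)=ie_1-hD_te_1=\Oh_{L^2}.
\]
By Duhamel's formula, $u(t)=U(t)u(0)+\Oh_{L^2}$.

\step{Step 2: Crossing a collision.}
The orbit of $z_0$ has finitely many collisions during $[0,t_0]$. Until the first one, at time $t_1$, the usual construction for smooth potentials gives an approximate solution $K(t,x,x')$, Lagrangian on $\Lambda$, with $K(0)$ the kernel of $A$.

Choose $\epsilon$ small, and then shrink the microsupport of $A$. We can arrange that all orbits starting in it lie in $\mathcal N$ for $|t-t_1|\leq2\epsilon$, and avoid $y=0$ for $\epsilon/2\leq|t-t_1|\leq2\epsilon$. For $t$ near $t_1-\epsilon$, the maps $\K$ and $J$ are elliptic Fourier integral operators on the microsupport of $K$. There we may write $K=c_0\K\mathcal T+\Oh$, with $\mathcal T(t,y,x')$ Lagrangian. Lemma \ref{lem:conj} and the identity $\K=J|y|^2$ give
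\begin{equation}\label{eq:bigP}
(hD_t+\Hh)c_0\K\mathcal T=c_0J\,\mathbf P\mathcal T+\Oh_{H_h^{-1}},\qquad\mathbf P:=|y|^2hD_t+P.
\end{equation}
Hence $\mathbf P\mathcal T=\Oh$ for $t$ near $t_1-\epsilon$.

The principal symbol of $\mathbf P$ is the smooth real function $p$ of \eqref{eq:p}. By \eqref{eq:transv}, its Hamiltonian field does not vanish. The flow-out of $\Lambda$ under this field is a smooth Lagrangian, with coordinates $(s,z)$, and it is the continuation of $\Lambda$ across $y=0$. By (L1), $\mathcal T$ extends to a Lagrangian solution of $\mathbf P\mathcal T=\Oh$ up to times beyond $t_1+\epsilon$. By \eqref{eq:bigP} and \eqref{eq:norms}, $c_0\K\mathcal T$ is an approximate solution in the sense of Step 1. The estimates hold uniformly in $x'$, which ranges over a compact set, and for all $t$-derivatives.

For $t$ near $t_1+\epsilon$ we again have $y\neq0$. So $c_0\K\mathcal T$ is an ordinary Lagrangian distribution on $\Lambda$ there, and (L1) continues it until the next collision. After finitely many repetitions we reach $t_0$. By Step 1, the result is the kernel of $U(t)A$, modulo $\Oh_{L^2\to L^2}$.

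\step{Step 3: The symbols.}
The initial points whose orbits collide in a bounded time interval lie in the flow-out of $\C$. This set has dimension $d+1<2d$, so its complement is dense. At a point of the complement, we may microlocalize $A$ further and use the theory for smooth potentials. This gives the stated symbol, with the usual phase and Maslov factor. The symbol constructed in Step 2 is smooth, so (1) follows by continuity.

For (2), recall from \eqref{eq:norms} that $\K|y|^{-1}$ is an isometry. Where $y\neq0$, the symbol of $\mathcal T$ is therefore that of $K$ divided by $|y|$. Since $|y|^{-1}|dt|^{1/2}=|ds|^{1/2}$, continuity gives (2).
\end{proof}

Theorem \ref{th:prop} describes the states that enter a nucleus from outside. The last lemma says that, at bounded energy, there are no others.

\begin{lem}\label{lem:hide}
Fix $E$ and a nucleus $q$. Let $t_0>0$ be small, and let $b\in C_c^\infty(M)$ be real, equal to $1$ near $q$, and supported sufficiently close to $q$. Then
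\[
\Gamma=\Sig\cap\operatorname{supp}(b\circ\Phi_{t_0})
\]
is a compact subset of $T^*M^\circ$. If $Q\in\Pc$ is microlocally the identity near $\Gamma$, then
\[
bU(t_0)(1-Q)\Pi=\Oh_{L^2\to L^2}.
\]
\end{lem}

\begin{proof}
For small $t_0$, the compact set $\Phi_{-t_0}(\C_q\cap\Sig)$ is disjoint from $\C$. The set $\Gamma$ is compact and shrinks to this set with $\operatorname{supp}b$. This proves the first claim.

Let $\psi=\Pi\psi$ be normalized, and put $v=bU(t_0)(1-Q)\psi$ and $u(t)=U(t)v$. All estimates below are uniform in $\psi$ and in $t\in[0,1]$. The $k$-fold commutators of $\Hh$ with $b$ and with $Q$ are $h^k$ times semiclassical operators compactly supported in $M^\circ$. Local elliptic regularity therefore gives
\begin{equation}\label{eq:loc}
\|(\Hh-E)^ku(t)\|\leq C_kh^{k/2},\qquad k\geq0.
\end{equation}
By the spectral theorem, it follows that $\|\Hh u\|\leq C\|v\|+\Oh$.

\step{Step 1: $u$ is negligible away from the nuclei.}
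We show that $u=\Oh$ in $H_h^2$ on compact subsets of $M^\circ$. Off $\Sigma_E$, including fiber infinity, this follows from \eqref{eq:loc} and a local parametrix for $(\Hh-E)^k$. By compactness and taking adjoints, it remains to prove that
\begin{equation}\label{eq:adj}
(1-Q^*)U(-t_0)\,b\,U(-t)A=\Oh
\end{equation}
for $A$ microlocalized near a given $z\in\Sigma_E$ and $t$ near a given time. Let $z_1=\Phi_{-t}(z)$.

If $z_1$ does not lie over $\operatorname{supp}b$, then $bU(-t)A=\Oh$ by Theorem \ref{th:prop} and Lemma \ref{lem:conj}. Otherwise $z_2=\Phi_{-t_0}(z_1)\in\Gamma$, and we write
\[
U(-t_0)bU(-t)A=U(-t_0-t)A-U(-t_0)(1-b)U(-t)A.
\]
The range of the first term is microlocalized near $z_2$, by Theorem \ref{th:prop}(1). The second term is $\Oh$ if $z_1\in\C_q$, because $b=1$ near $q$. If $z_1\notin\C_q$, two applications of Theorem \ref{th:prop}(1) show that its range is also microlocalized near $z_2$. As $1-Q^*$ vanishes microlocally near $z_2$, \eqref{eq:adj} follows.

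\step{Step 2: A virial estimate.}
Fix a small $\delta>0$. Let $\varrho$ be a smooth cutoff supported in $\{|x|<\delta\}$ and equal to $1$ near $q$, and put $w=\varrho u$. By Step 1, $(hD_t+\Hh)w=\Oh$ in $L^2$ and $w(0)=v+\Oh$. Hence $w=u+\Oh$, and in particular $\|w(t)\|=\|v\|+\Oh$.

Let $\mathsf D=\frac12(x\cdot hD+hD\cdot x)$. Dilations preserve $H^1$, and the quadratic form of $\Hh$ is differentiable along them. The virial identity therefore holds for $w$ in the sense of forms. Together with the expression for the energy, it reads
\begin{align*}
\frac d{dt}\langle\mathsf Dw,w\rangle&=\|hDw\|^2-Z_0\langle|x|^{-1}w,w\rangle+R_1,\\
\langle\Hh w,w\rangle&=\tfrac12\|hDw\|^2-Z_0\langle|x|^{-1}w,w\rangle+R_2.
\end{align*}
Here
\[
|R_i|\leq C\big(\delta^2\|hDw\|^2+\|hDw\|\|w\|+\|w\|^2\big)+\Oh,
\]
with $C$ independent of $\delta$. Also $|\langle\Hh w,w\rangle|\leq C\|v\|^2+\Oh$.

Since $|x|^{-1}\geq\delta^{-1}$ on $\operatorname{supp}w$, the second identity gives, for small $\delta$,
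\begin{equation}\label{eq:kin}
\|hDw\|^2\geq c\,\delta^{-1}\|v\|^2-\Oh.
\end{equation}
Subtracting the two identities and using \eqref{eq:kin}, we find
\[
\frac d{dt}\langle\mathsf Dw,w\rangle\geq\frac18\|hDw\|^2-\Oh.
\]
Multiply by $\vartheta(t)^2$, where $0\neq\vartheta\in C_c^\infty((0,1);\R)$, and integrate by parts. Since $|\langle\mathsf Dw,w\rangle|\leq\delta\|hDw\|\|w\|$, the Cauchy--Schwarz inequality gives
\[
\int\vartheta^2\|hDw\|^2dt\leq C\delta^2\|v\|^2+\Oh.
\]
With \eqref{eq:kin}, this yields $\|v\|^2\leq C\delta^3\|v\|^2+\Oh$. Choosing $\delta$ so that $C\delta^3<\frac12$ proves that $v=\Oh$.
\end{proof}

\begin{thebibliography}{WYZ25}

\bibitem[Bog89]{B89} Bogomolny, E.~B. Photoabsorption by atoms in external fields near the ionization threshold. \emph{Sov. Phys. JETP}, 69:275--283, 1989.

\bibitem[BU91]{BU91} Brummelhuis, R. and Uribe, A. A semi-classical trace formula for Schr\"odinger operators. \emph{Comm. Math. Phys.}, 136:567--584, 1991.

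\bibitem[CJK08]{CJK08} Castella, F., Jecko, T., and Knauf, A. Semiclassical resolvent estimates for Schr\"odinger operators with Coulomb singularities. \emph{Ann. Henri Poincar\'e}, 9:775--815, 2008.

\bibitem[CRR99]{CRR99} Combescure, M., Ralston, J., and Robert, D. A proof of the Gutzwiller semiclassical trace formula using coherent states decomposition. \emph{Comm. Math. Phys.}, 202:463--480, 1999.

\bibitem[DD88]{DD88} Du, M.~L. and Delos, J.~B. Effect of closed classical orbits on quantum spectra: ionization of atoms in a magnetic field, I, II. \emph{Phys. Rev. A}, 38:1896--1930, 1988.

\bibitem[DG75]{DG75} Duistermaat, J.~J. and Guillemin, V. The spectrum of positive elliptic operators and periodic bicharacteristics. \emph{Invent. Math.}, 29:39--79, 1975.

\bibitem[Dui74]{D74} Duistermaat, J.~J. Oscillatory integrals, Lagrange immersions and unfolding of singularities. \emph{Comm. Pure Appl. Math.}, 27:207--281, 1974.

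\bibitem[Foc35]{F35} Fock, V. Zur Theorie des Wasserstoffatoms. \emph{Z. Phys.}, 98:145--154, 1935.

\bibitem[FW17]{FW17} Ford, G.~A. and Wunsch, J. The diffractive wave trace on manifolds with conic singularities. \emph{Adv. Math.}, 304:1330--1385, 2017.

\bibitem[GK91]{GK91} G\'erard, C. and Knauf, A. Collisions for the quantum Coulomb Hamiltonian. \emph{Comm. Math. Phys.}, 143:17--26, 1991.

\bibitem[GS13]{GS13} Guillemin, V. and Sternberg, S. \emph{Semi-classical analysis}. International Press, 2013.

\bibitem[GT69]{GT69} Garton, W.~R.~S. and Tomkins, F.~S. Diamagnetic Zeeman effect and magnetic configuration mixing in long spectral series of Ba I. \emph{Astrophys. J.}, 158:839--845, 1969.

\bibitem[Gut71]{G71} Gutzwiller, M.~C. Periodic orbits and classical quantization conditions. \emph{J. Math. Phys.}, 12:343--358, 1971.

\bibitem[Hol86]{H86} Holle, A., Wiebusch, G., Main, J., Hager, B., Rottke, H., and Welge, K.~H. Diamagnetism of the hydrogen atom in the quasi-Landau regime. \emph{Phys. Rev. Lett.}, 56:2594--2597, 1986.

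\bibitem[IS93]{IS93} Ivrii, V. and Sigal, I.~M. Asymptotics of the ground state energies of large Coulomb systems. \emph{Ann. of Math.}, 138:243--335, 1993.

\bibitem[Ker05]{K05} Keraani, S. Wigner measures dynamics in a Coulomb potential. \emph{J. Math. Phys.}, 46:063512, 2005.

\bibitem[Kna02]{Kn02} Knauf, A. The $n$-centre problem of celestial mechanics for large energies. \emph{J. Eur. Math. Soc.}, 4:1--114, 2002.

\bibitem[Loh25]{L25} Lohr, N. Semiclassical measures of eigenfunctions of the attractive Coulomb operator. \emph{Ann. Henri Poincar\'e}, published online, 2025.

\bibitem[Loh26]{L26} Lohr, N. Semiclassical measures through Coulomb collisions. arXiv:2607.14313, 2026.

\bibitem[Mei92]{Me92} Meinrenken, E. Semiclassical principal symbols and Gutzwiller's trace formula. \emph{Rep. Math. Phys.}, 31:279--295, 1992.

\bibitem[Mil83]{Mi83} Milnor, J. On the geometry of the Kepler problem. \emph{Amer. Math. Monthly}, 90:353--365, 1983.

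\bibitem[Mos70]{M70} Moser, J. Regularization of Kepler's problem and the averaging method on a manifold. \emph{Comm. Pure Appl. Math.}, 23:609--636, 1970.

\bibitem[PU96]{PU96} Paul, T. and Uribe, A. On the pointwise behavior of semi-classical measures. \emph{Comm. Math. Phys.}, 175:229--258, 1996.

\bibitem[SZ02]{SZ02} Sj\"ostrand, J. and Zworski, M. Quantum monodromy and semi-classical trace formulae. \emph{J. Math. Pures Appl.}, 81:1--33, 2002.

\bibitem[WYZ25]{WYZ25} Wunsch, J., Yang, M., and Zou, Y. A Gutzwiller trace formula for singular potentials. Preprint, 2025.

\bibitem[Zwo12]{Z12} Zworski, M. \emph{Semiclassical analysis}. Graduate Studies in Mathematics 138, American Mathematical Society, 2012.

\end{thebibliography}
\end{document}
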